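\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand\eps{\epsilon}
\newcommand\oo{^{\omega\omega}}
\newcommand\At{\widetilde A}
\newcommand\Ints{\mathbf Z}
\newcommand\Reals{\mathbf R}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title[Hyperinvariant subspaces of $B$--circular operators]{Coincidence sets and hyperinvariant subspaces of $B$--circular operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dykema attached an $L^\infty([0,1])$--circular operator $z_\eta$ to each measure $\eta$ on the unit square with bounded marginal densities. He found a nontrivial hyperinvariant subspace when $\eta$ is triangular, is a multiple of Lebesgue measure on one small triangle, and has bounded density on another.

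We prove that it suffices for $\eta$ not to be singular. More generally, it suffices that $\eta$ not be carried by countably many sets $\{(s,t)\mid f(s)=f(t)\}$, where $f$ has null level sets. We determine exactly which measures can take the place of Lebesgue measure in the first statement.

We also show that if a nonzero R--diagonal operator over an arbitrary tracial von Neumann algebra $B$ has no nontrivial hyperinvariant subspace, then $B$ contains an everywhere oscillating sequence of almost invariant projections.
\end{abstract}

\maketitle

\section{Introduction}

A closed subspace is \emph{hyperinvariant} for a Hilbert space operator $T$ if every bounded operator commuting with $T$ maps it into itself. Haagerup and Schultz~\cite{HS} proved that an element of a tracial von Neumann algebra has a nontrivial hyperinvariant subspace whenever its Brown measure is not a point mass. Recent preprints of OpenAI~\cite{O1,O2} (see also~\cite{MT}) give nonzero quasinilpotent operators that have none, even in the hyperfinite II$_1$--factor. So it remains to find out, within natural families of operators, where the dividing line lies.

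We study this question for a family introduced by Dykema~\cite{D}. Call a finite Borel measure $\eta$ on $[0,1]^2$ \emph{admissible} if both of its marginals have bounded densities. Such a measure determines an $L^\infty([0,1])$--circular operator $z_\eta$ in a tracial von Neumann algebra, whose covariance is given by
\begin{equation}\label{eq:cov}
\tau(g\,z_\eta\,h\,z_\eta^*)=\int g(s)h(t)\,d\eta(s,t),\qquad g,h\in L^\infty([0,1]).
\end{equation}
Lebesgue measure on the square gives Voiculescu's circular operator. Its restriction to $\{s\le t\}$ gives the quasinilpotent DT--operator, for which Dykema and Haagerup~\cite{DH} constructed hyperinvariant subspaces. By \cite[Theorem 5.8]{D}, $z_\eta$ has a nontrivial hyperinvariant subspace if
\begin{enumerate}
\item $\eta$ is carried by $\{s\le t\}$;
\item on some triangle $\{c\le s\le t\le d\}$, with $c<d$, it is a positive multiple of Lebesgue measure;
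\item on some triangle $\{a\le s\le t\le1\}$, with $a<1$, it has bounded density.
\end{enumerate}
That theorem allows a block triangular version of (i). We know of no later published extension of it to other $z_\eta$ with Brown measure $\delta_0$.

We show that (i) and (iii) can be dropped, and that (ii) can be weakened to the requirement that $\eta$ is not singular with respect to Lebesgue measure. In fact much less is needed. A \emph{coincidence set} is a set
\[
R_f=\{(s,t)\in[0,1]^2\mid f(s)=f(t)\},
\]
where $f:[0,1]\to\Reals$ is a Borel function all of whose level sets are Lebesgue null. Coincidence sets have zero area. Our main result, Theorem~\ref{thm:main}, says that
\begin{quote}
\emph{$z_\eta$ has a nontrivial hyperinvariant subspace unless $\eta$ is carried by a countable union of coincidence sets.}
\end{quote}
This applies to many singular measures as well (Example~\ref{ex:cantor}). It is optimal among hypotheses that, like (ii), concern only a piece of $\eta$, in the following sense. By Theorem~\ref{thm:iff}, these two properties of an admissible measure $\eta_0$ are equivalent:
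\begin{itemize}
\item[(a)] $z_\eta$ has a nontrivial hyperinvariant subspace for every admissible $\eta$ that is not singular with respect to $\eta_0$;
\item[(b)] off the diagonal, $\eta_0$ gives no mass to any coincidence set.
\end{itemize}
We do not decide every individual $\eta$. In particular, we do not settle whether (i) alone suffices for nonzero $\eta$.

Much of the argument uses neither commutativity nor the Gaussian property. Theorem~\ref{thm:Rdiag} treats R--diagonal operators, in the sense of \'Sniady and Speicher~\cite{SS}, over any tracial von Neumann algebra $B$. It yields a hyperinvariant subspace as soon as one of the maps $a\mapsto E_B(T^kaT^{*k})$ dominates a nonzero compact positive map.

In \S\ref{sec:ultra} we attach two projections in an ultrapower to an operator without hyperinvariant subspaces. They come from the spectral resolutions of $T^{*n}T^n$ and $T^nT^{*n}$, whose use goes back to~\cite{AE,FJKP,D,HS}. No formula for the singular numbers of $T^n$ is needed. In \S\ref{sec:Rdiag} we use the fact that, for R--diagonal $T$, these two projections are free with amalgamation. The main result is proved in \S\ref{sec:main}, and the examples showing its optimality are constructed in \S\ref{sec:none}.

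\section{Hyperinvariant projections in ultrapowers}\label{sec:ultra}

Let $M$ be a von Neumann algebra with separable predual and a faithful normal tracial state $\tau$, acting on $L^2(M)$. We write $E_N$ for the trace--preserving conditional expectation onto a subalgebra $N$. The Brown measure~\cite{Br} of $T\in M$ is denoted $\mu_T$; its barycenter is $\tau(T)$. We use the following known results.
\begin{itemize}
\item The projections onto $T$--hyperinvariant subspaces lie in $W^*(T)$ and do not depend on the faithful normal representation \cite[Proposition 2.1, Theorem 2.5]{D}. So their existence depends only on the $*$--moments of $T$.
\item If $\mu_T$ is not a point mass, then $T$ has a nontrivial hyperinvariant subspace. If $\mu_T=\delta_0$, then the distribution of $|T^n|^{1/n}$ converges weakly to $\delta_0$ \cite[Theorems 1.1 and 2.2]{HS}.
\end{itemize}
Consider the hypothesis
\begin{equation}\label{eq:N}
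T\ne0,\quad\tau(T)=0,\quad T\text{ has no nontrivial hyperinvariant subspace.}\tag{N}
\end{equation}
It passes to $T^*$, and it implies that $\ker T=0$ and $\mu_T=\delta_0$.

For a projection $p$, let $y[p]$ be the range projection of $yp$. If $y$ is injective, then $\tau(y[p])=\tau(p)$. If $y$ is invertible, then $y[p\wedge q]=y[p]\wedge y[q]$. We will also use $\tau(p\wedge q)\le\tau(pq)$.

\begin{lemma}\label{lem:push}
In a tracial von Neumann algebra, let $y$ be injective and let $p,q,r$ be projections. Suppose $y^*y\ge a^2(1-q)$ and $\|ry\|\le\kappa a$, where $a>0$. Then for each $\eps\in(0,1)$ there is a projection $F\le y[p]$ with
\[
\|rF\|\le\kappa/\sqrt\eps,\qquad \tau(F)=\tau\big(1_{(\eps,1]}(p(1-q)p)\big).
\]
As $\eps\downarrow0$, this trace increases to $\tau(p)-\tau(p\wedge q)$.
\end{lemma}
\begin{proof}
Put $G=1_{(\eps,1]}(p(1-q)p)\le p$ and $F=y[G]$. For $\xi$ in the range of $G$ we have $\|y\xi\|\ge a\sqrt\eps\,\|\xi\|$ and $\|ry\xi\|\le\kappa a\|\xi\|$. The last assertion holds because $p(1-q)p$ has support $p-p\wedge q$.
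\end{proof}

Fix a free ultrafilter $\omega$ on the positive integers. Let $M^\omega$ be the tracial ultrapower and put $M\oo=(M^\omega)^\omega$. We regard $M\subseteq M^\omega\subseteq M\oo$ by means of constant sequences. There is a second trace--preserving embedding $x\mapsto x^\sharp$ of $M^\omega$ in $M\oo$, obtained by reading a sequence $(x_j)$ in $M$ as a sequence in $M^\omega$. It is the identity on $M$, and
\begin{equation}\label{eq:indep}
\tau(xy^\sharp)=\lim_{j\to\omega}\tau(xy_j)=\tau\big(E_M(x)E_M(y)\big),\qquad x,y\in M^\omega.
\end{equation}

A bounded operator $A$ on $L^2(M)$ induces an operator $\At$ on $L^2(M^\omega)$ by
\[
\langle\At\xi,\zeta\rangle=\lim_{k\to\omega}\langle A\xi_k,\zeta_k\rangle,\qquad\xi=(\xi_k),\ \zeta=(\zeta_k)\in M^\omega.
\]
The map $A\mapsto\At$ is a unital, contractive, $*$--preserving $M$--bimodule map, and $\At\xi=A\xi$ for $\xi\in L^2(M)$.

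\begin{defi}
A projection $F\in M^\omega$ is \emph{asymptotically hyperinvariant} for $T\in M$ if $(1-F)\At F=0$ for every bounded operator $A$ on $L^2(M)$ that commutes with $T$.
\end{defi}

Such an $F$ is $T$--invariant, and $1-F$ is asymptotically hyperinvariant for $T^*$. The next result says that under \eqref{eq:N} it cannot favor any part of $M$. The proof rescales the inner product, in the spirit of operator scaling~\cite{G}, using shorted operators~\cite{AT}.

\begin{prop}\label{prop:balance}
Assume \eqref{eq:N}, and let $F$ be asymptotically hyperinvariant for $T$, with $\tau(F)=\frac12$. Then $\tau(F\wedge q^\sharp)\le\frac12\tau(q)$ for every projection $q\in M^\omega$.
\end{prop}
\begin{proof}
For positive invertible $\rho\in M$, put
\[
F_\rho=\rho^{-1/2}[F],\qquad\Psi(\rho)=\rho^{1/2}E_M(F_\rho)\rho^{1/2}.
\]
The operator $\rho^{1/2}F_\rho\rho^{1/2}$ is the largest $X\in FM^\omega F$ with $0\le X\le\rho$, as one sees on conjugating by $\rho^{-1/2}$. Hence $\Psi$ is order preserving, and the sequence
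\[
\rho_0=1,\qquad\rho_{n+1}=1+2\Psi(\rho_n)
\]
is increasing. So $\sigma_n=\rho_n^{-1}$ decreases to some $\sigma\ge0$. Put $h_n=E_M(F_{\rho_n})$ and
\[
y_n=\sigma_n^{1/2}\rho_{n+1}\sigma_n^{1/2}-1=\sigma_n+2h_n-1.
\]
Then $0\le y_n\le2$. Since $\tau(h_n)=\frac12$, we have $\tau(y_n)=\tau(\sigma_n)$.

Let $A$ be a contraction commuting with $T$. We show by induction that $A\rho_nA^*\le\rho_n$, which means that $A_n=\sigma_n^{1/2}A\rho_n^{1/2}$ is a contraction. If this holds for $n$, then $\At_n$ is a contraction leaving the range of $F_{\rho_n}$ invariant. Thus $\At_nF_{\rho_n}\At_n^*\le F_{\rho_n}$. Evaluating on vectors of $L^2(M)$ gives $A_nh_nA_n^*\le h_n$. This says $A\Psi(\rho_n)A^*\le\Psi(\rho_n)$, which gives the claim for $n+1$.

From $A_n^*A_n\le1$ we get $A^*\sigma_nA\le\sigma_n$, and so $A^*\sigma A\le\sigma$. Therefore $\ker\sigma$ is hyperinvariant, and $\sigma$ is either zero or injective. Now
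\[
\sigma_n-\sigma_{n+1}=\sigma_n^{1/2}\big(1-(1+y_n)^{-1}\big)\sigma_n^{1/2}\ge\tfrac13\sigma_n^{1/2}y_n\sigma_n^{1/2},
\]
so $\tau(\sigma y_n)\le\tau(\sigma_ny_n)\to0$. If $\sigma$ were injective, boundedness of $(y_n)$ would give $\tau(\sigma_n)=\tau(y_n)\to0$, which is absurd. Hence $\sigma=0$, and $\|2h_n-1\|_1\le2\tau(\sigma_n)\to0$.

Finally, let $q_n=\rho_n^{-1/2}[q]$. By \eqref{eq:indep},
\[
\tau(F\wedge q^\sharp)=\tau(F_{\rho_n}\wedge q_n^\sharp)\le\tau(h_nq_n)\le\tfrac12\tau(q)+\|h_n-\tfrac12\|_1.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:gap}
Assume \eqref{eq:N}, and let $D_n(t)=\tau(1_{[0,t]}(|T^n|))$. There are integers $n_k\ge1$ and numbers $a_k>0$ such that both $D_{n_k}(a_k)$ and $D_{n_k}(ka_k)$ tend to $\frac12$.
\end{lemma}
\begin{proof}
For $t,\delta>0$ we have
\begin{equation}\label{eq:Dn}
D_n(t/\delta)\ge D_{n+1}(t)-D_1(\delta).
\end{equation}
Indeed, intersect the range of $1_{[0,t]}(|T^{n+1}|)$ with the kernel of $1_{[0,\delta]}(|T|)T^n$. The projection onto this intersection has trace at least $D_{n+1}(t)-D_1(\delta)$. Vectors in it satisfy $\delta\|T^n\xi\|\le\|T^{n+1}\xi\|\le t\|\xi\|$, so it meets the range of $1_{(t/\delta,\infty)}(|T^n|)$ trivially. This proves \eqref{eq:Dn}.

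Let $s_n=\min\{t\mid D_n(t)\ge\frac12\}$. Then $s_n>0$ because $T$ is injective, and $s_n^{1/n}\to0$ because $\mu_T=\delta_0$. So we can choose $n_k$ with $k^2s_{n_k+1}<s_{n_k}$. With $a_k=ks_{n_k+1}$, inequality \eqref{eq:Dn} gives
\[
\tfrac12-D_1(1/k)\le D_{n_k}(a_k)\le D_{n_k}(ka_k)<\tfrac12,
\]
and $D_1(1/k)\to0$.
\end{proof}

\begin{thm}\label{thm:pair}
Assume \eqref{eq:N}. There are $T$--invariant projections
\[
p\in W^*(T^{*n}T^n\mid n\ge1)^\omega,\qquad e\in W^*(T^nT^{*n}\mid n\ge1)^\omega,
\]
both of trace $\frac12$, such that
\begin{enumerate}
\item $\tau(F\wedge q^\sharp)\le\frac12\tau(q)$ for $F\in\{p,1-p,e,1-e\}$ and all projections $q\in M^\omega$;
\item $\tau(p\wedge e^\sharp)=\frac14$.
\end{enumerate}
\end{thm}
\begin{proof}
With $n_k,a_k$ from Lemma~\ref{lem:gap}, put
\[
P_k^-=1_{[0,a_k]}(|T^{n_k}|),\qquad P_k^+=1_{[0,ka_k]}(|T^{n_k}|).
\]
These two sequences define the same projection $p\in M^\omega$, of trace $\frac12$. If $A$ commutes with $T$, then
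\[
ka_k\|(1-P_k^+)AP_k^-\|\le\|T^{n_k}AP_k^-\|=\|AT^{n_k}P_k^-\|\le a_k\|A\|.
\]
So $p$ is asymptotically hyperinvariant for $T$. Define $Q_k^\pm$ in the same way from $|T^{*n_k}|$, which has the same distribution as $|T^{n_k}|$. These give an asymptotically hyperinvariant projection for $T^*$, and we call it $1-e$. Now (i) follows from Proposition~\ref{prop:balance} for $T$ and $T^*$. In particular, $\tau(p\wedge e^\sharp)\le\frac14$ and $\tau(p\wedge p^\sharp)\le\frac14$.

Fix $\eps\in(0,1)$ and apply Lemma~\ref{lem:push} in $M^\omega$, with $y=T^{n_j}$, $q=P_j^+$, $r=Q_j^-$, $a=ja_j$ and $\kappa=1/j$. Since $p$ is $T$--invariant, we get projections $F_j\le p$ with $\|Q_j^-F_j\|\to0$. So $(F_j)\in M\oo$ lies under $p\wedge e^\sharp$. The distribution of $p(1-P_j^+)p$ converges weakly along $\omega$ to that of $p(1-p^\sharp)p$, and $(\eps,1]$ is open in $[0,1]$. Hence
\[
\tau(p\wedge e^\sharp)\ge\lim_{j\to\omega}\tau(F_j)\ge\tau\big(1_{(\eps,1]}(p(1-p^\sharp)p)\big).
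\]
Letting $\eps\downarrow0$ gives $\tau(p\wedge e^\sharp)\ge\frac12-\tau(p\wedge p^\sharp)\ge\frac14$.
\end{proof}

\section{$B$--valued R--diagonal operators}\label{sec:Rdiag}

For a projection $F$ and a unital von Neumann subalgebra $N$, let $s_N(F)$ be the least projection of $N$ that dominates $F$. It is the support of $E_N(F)$.

The trace formula in the next lemma is known; see \cite[Theorem 2.2]{At} and the related work~\cite{BBL}. We include a short proof, similar to an argument of Linnell~\cite{L} for free groups.

\begin{lemma}\label{lem:free}
Let $N_1,N_2$ be subalgebras of a tracial von Neumann algebra that are free over a common subalgebra $C$. Let $p_i\in N_i$ be projections and put $b=s_C(p_1\wedge p_2)$. Then $b\le p_1\vee p_2$, and
\[
\tau(p_1\wedge p_2)=\tau(p_1\wedge b)+\tau(p_2\wedge b)-\tau(b).
\]
\end{lemma}
\begin{proof}
Write $L^2(N_1\vee N_2)=L^2(C)\oplus H_1\oplus H_2$, where $H_i$ is the closed span of the alternating centered words whose last letter is in $N_i$. Let $\Pi_0,\Pi_1,\Pi_2$ be the three projections. Then $\Pi_2$ commutes with the left action of $N_1$, and $\Pi_1$ with that of $N_2$.

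Put $r=p_1\wedge p_2$ and $r'=1-p_1\vee p_2$. We have $r'\Pi_2r=r'p_1\Pi_2r=0$, and likewise $r'\Pi_1r=0$. Since $r'r=0$, also $r'\Pi_0r=0$. Compressing by $\Pi_0$ gives $E_C(r')E_C(r)=0$. Thus $b\le p_1\vee p_2$.

Apply this to $p_1\wedge b$ and $p_2\wedge b$, which have the same meet $r$. We get $b=(p_1\wedge b)\vee(p_2\wedge b)$, and the trace formula follows.
\end{proof}

Let $B\subseteq M$ be a unital von Neumann subalgebra. An operator $T\in M$ is \emph{R--diagonal over $B$} if the only nonzero $B$--valued free cumulants of $(T,T^*)$ are the alternating ones of even length. This includes all $B$--circular operators. An equivalent condition is that $T$ has the same $B$--valued $*$--moments as $uT$, where $u$ is the canonical Haar unitary in $M*_B(B\mathbin{\overline\otimes}L(\Ints))$; see \cite{SS} and \cite[Theorem 3.1]{BD}.

Our conclusions depend only on these $*$--moments. So we enlarge $M$ and assume that $T=ux$, where $u$ commutes with $B$, $E_B(u^n)=0$ for $n\ne0$, and $u$ and $x$ are $*$--free over $B$. The elements $x_i=u^{-i}xu^i$, $i\in\Ints$, are then $*$--free over $B$. Put
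\[
N_{<m}=W^*(B,x_i\mid i<m),\qquad N_{\ge0}=W^*(B,x_i\mid i\ge0).
\]
From $T^n=u^nx_{n-1}\cdots x_0=x_{-1}\cdots x_{-n}u^n$ we obtain
\begin{equation}\label{eq:pastfuture}
T^{*n}T^n\in N_{\ge0},\qquad T^nT^{*n}\in N_{<0}.
\end{equation}
Conditional expectations in ultrapowers are computed termwise. Hence $N_{<0}\oo$ and $N_{\ge0}\oo$ are free over $B\oo$.

\begin{lemma}\label{lem:support}
If $T=ux$ is injective and $F\in M\oo$ is a $T$--invariant projection, then $b=s_{B\oo}(F)$ is $T$--invariant.
\end{lemma}
\begin{proof}
By finiteness $T[F]=F$, that is, $x[F]=u^*Fu$. Let $g=s_{N_{<0}\oo}(F)$. Since $u^*N_{<0}u=N_{<1}$, the least projection of $N_{<1}\oo$ above $u^*Fu$ is $u^*gu$. The projection $x[g]$ lies in $N_{<1}\oo$ and dominates $x[F]$. So $u^*gu\le x[g]$. The traces agree, so equality holds, and $T[g]=g$.

We have $F\le g\le b$. Therefore $b$ is the support of $E(g)$, where $E=E_{B\oo}$. Put $y=(1-b)x\in N_{\ge0}\oo$. Then $yg=u^*(1-b)Tg=0$, and freeness gives
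\[
0=E(ygy^*)=E\big(yE(g)y^*\big).
\]
Hence $yb=0$, which means $(1-b)Tb=0$.
\end{proof}

Suppose now that $T\ne0$ has no nontrivial hyperinvariant subspace. As $E_B(T)=0$, hypothesis \eqref{eq:N} holds. Take $p,e$ from Theorem~\ref{thm:pair} and put $b=s_{B\oo}(p\wedge e^\sharp)$. By \eqref{eq:pastfuture}, $p\in N_{\ge0}\oo$ and $e^\sharp\in N_{<0}\oo$. Lemmas~\ref{lem:free} and~\ref{lem:support} give
\begin{gather}
(1-b)Tb=0,\qquad p\wedge e^\sharp\le b\le p\vee e^\sharp,\label{eq:b1}\\
\tfrac14=\tau(p\wedge b)+\tau(e^\sharp\wedge b)-\tau(b).\label{eq:b2}
\end{gather}

\begin{thm}\label{thm:Rdiag}
Let $T\ne0$ be R--diagonal over $B$, and suppose it has no nontrivial hyperinvariant subspace. Then there are projections $b_n\in B$ such that $\|(1-b_n)Tb_n\|_2\to0$ and $b_n$ converges weakly to an element $f$ with $\ker f=\ker(1-f)=0$.
\end{thm}
\begin{proof}
Let $f=E_B(b)$, and let $r\in B$ be its support. Then $p\wedge e^\sharp\le b\le r$. Using Theorem~\ref{thm:pair}(i) twice, we get
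\[
\tfrac14=\tau\big(p\wedge(e\wedge r)^\sharp\big)\le\tfrac12\tau(e\wedge r)\le\tfrac14\tau(r).
\]
So $r=1$. The projection $(1-p)\wedge(1-e)^\sharp$ also has trace $\frac14$, and it lies under $1-b$. The same argument then shows that $1-f$ has support $1$.

Represent $b$ by projections $b_{jk}\in B$. In the iterated limit along $\omega$, we have $\|(1-b_{jk})Tb_{jk}\|_2\to0$ and $b_{jk}\to f$ weakly. Since the predual of $B$ is separable, the required sequence can be selected from the $b_{jk}$.
\end{proof}

\begin{cor}\label{cor:compact}
Let $T$ be R--diagonal over $B$. Suppose there are $k\ge1$ and a nonzero positive linear map $\Phi:B\to B$ such that $\Phi(a)\le E_B(T^kaT^{*k})$ for $a\ge0$, and $\Phi$ maps the unit ball of $B$ to a $\|\cdot\|_2$--precompact set. Then $T$ has a nontrivial hyperinvariant subspace.
\end{cor}
\begin{proof}
Otherwise take $b_n$ and $f$ from Theorem~\ref{thm:Rdiag}. Then
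\[
0\le\tau\big((1-b_n)\Phi(b_n)\big)\le\|(1-b_n)T^kb_n\|_2^2\to0.
\]
The map $\Phi$ is normal, being dominated by a normal map. By precompactness, $\Phi(b_n)\to\Phi(f)$ in $\|\cdot\|_2$. Thus $\tau((1-f)\Phi(f))=0$, and so $\Phi(f)=0$. Since $f$ has support $1$, normality gives $\Phi(1)=0$, a contradiction.
\end{proof}

For example, let $c$ be a circular operator $*$--free from $B$, and let $a_i,a_i'\in B$. Every nonzero finite sum $\sum a_ica_i'$ is $B$--circular with covariance of finite rank, so it has a nontrivial hyperinvariant subspace.

\section{Hyperinvariant subspaces for $L^\infty([0,1])$--circular operators}\label{sec:main}

From now on $B=L^\infty([0,1])$, and $|A|$ is the Lebesgue measure of a set $A$. Commutativity lets us bound the terms of \eqref{eq:b2} by linear functionals of $b$. The next proof is a version of Edmonds' greedy argument for submodular functions~\cite{Ed}.

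\begin{lemma}\label{lem:linear}
Let $F\in M^\omega$ be a projection of trace $\frac12$, with $\tau(F\wedge q)\le\frac12\tau(q)$ for all projections $q\in B$. Then there is $\phi\in B^\omega$ with $0\le\phi\le1$ and $E_B(\phi)=\frac12$ such that, for all projections $b\in B\oo$,
\begin{equation}\label{eq:linear}
\tau(F\wedge b)\le\tau(\phi b),\qquad\tau(F^\sharp\wedge b)\le\tau(\phi^\sharp b).
\end{equation}
\end{lemma}
\begin{proof}
For positive invertible $d\in B$, put $\phi_d=E_{B^\omega}(d[F])$. Since $d[b]=b$,
\[
\tau(F\wedge b)=\tau(d[F]\wedge b)\le\tau(d[F]\,b)=\tau(\phi_db),
\]
and similarly for $F^\sharp$. So \eqref{eq:linear} holds for every $\phi$ in the weak$^*$ closed convex hull $\mathcal C$ of the $\phi_d$. It remains to show that $\frac12\in E_B(\mathcal C)$.

If not, separation gives $\delta>0$ and a real function $h\in L^1([0,1])$, which we may take to be simple, with
\begin{equation}\label{eq:sep}
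\tau(h\,d[F])\ge\tfrac12\tau(h)+\delta\qquad\text{for all }d.
\end{equation}
Let $c_0<\dots<c_m$ be the values of $h$, and let $q_i=\chi_{\{h\ge c_i\}}$. Then $h=c_0+\sum_{i\ge1}(c_i-c_{i-1})q_i$. Apply Lemma~\ref{lem:push} to the projection $F$, with $y=d_n=\exp(-nh)$, $q=r=q_i$, $a=\exp(-nc_{i-1})$ and $\kappa=\exp(-n(c_i-c_{i-1}))$. It gives
\[
\tau(q_i\,d_n[F])\le\tau(F)-\tau\big(1_{(\eps,1]}(F(1-q_i)F)\big)+\kappa^2/\eps.
\]
Letting $n\to\infty$ and then $\eps\downarrow0$, we find
\[
\limsup_n\tau(q_i\,d_n[F])\le\tau(F\wedge q_i)\le\tfrac12\tau(q_i).
\]
Together with $\tau(d_n[F])=\frac12$, this contradicts \eqref{eq:sep}.
\end{proof}

\begin{defi}
An admissible measure $\eta$ is \emph{splittable} if there are Borel sets $A_n\subseteq[0,1]$ such that $\chi_{A_n}\to\frac12$ weakly and
\[
\eta\{(s,t)\mid\chi_{A_n}(s)\ne\chi_{A_n}(t)\}\to0.
\]
\end{defi}

\begin{thm}\label{thm:main}
Let $\eta$ be admissible, and suppose $z_\eta$ has no nontrivial hyperinvariant subspace. Then $\eta$ is a sum of two splittable measures. In particular, $\eta$ is carried by a countable union of coincidence sets.
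\end{thm}
\begin{proof}
We may assume $\eta\ne0$. Take $T=z_\eta$ in \S\ref{sec:Rdiag}, with $p,e,b$ as there. By Theorem~\ref{thm:pair}(i), Lemma~\ref{lem:linear} applies to $p$ and to $e$. Call the resulting elements $\phi$ and $\psi$, and put $v=\phi+\psi^\sharp-1$ in the commutative algebra $B\oo$. Since
\[
v=\phi\psi^\sharp-(1-\phi)(1-\psi^\sharp),
\]
its positive part satisfies $v_+\le\phi\psi^\sharp$. By \eqref{eq:b2}, \eqref{eq:linear} and \eqref{eq:indep},
\[
\tfrac14\le\tau(vb)\le\tau(v_+)\le\tau(\phi\psi^\sharp)=\tfrac14.
\]
So equality holds throughout. It follows that $v_+=\phi\psi^\sharp$ is supported under $b$, and that $v_-=(1-\phi)(1-\psi^\sharp)$ is supported under $1-b$. Now \eqref{eq:b1} gives
\begin{equation}\label{eq:product}
\tau\big((1-\phi)(1-\psi^\sharp)\,T\,\phi\psi^\sharp\,T^*\big)=0.
\end{equation}

Represent $\phi$ and $\psi$ by sequences of Borel functions $\phi_k,\psi_k$ with values in $[0,1]$. Let $\pi_\phi$ be the weak$^*$ limit along $\omega$, in $L^\infty(\eta)$, of $(1-\phi_k(s))\phi_k(t)$. Define $\pi_\psi$ similarly. By \eqref{eq:cov}, equation \eqref{eq:product} reads
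\[
0=\lim_{j\to\omega}\lim_{k\to\omega}\int(1-\phi_k(s))\phi_k(t)\,(1-\psi_j(s))\psi_j(t)\,d\eta=\int\pi_\phi\pi_\psi\,d\eta.
\]
Let $\eta_+$ be the restriction of $\eta$ to $\{\pi_\phi=0\}$ and put $\eta_-=\eta-\eta_+$. Then $\pi_\psi=0$ almost everywhere for $\eta_-$. By symmetry, it suffices to show that $\eta_+$ is splittable.

The marginals of $\eta_+$ are absolutely continuous and $\phi_k\to\frac12$ weakly along $\omega$. So $\int(\phi_k(s)-\phi_k(t))\,d\eta_+\to0$ along $\omega$. Combining this with $\int\pi_\phi\,d\eta_+=0$, we see that
\[
\gamma_k=\int\big((1-\phi_k(s))\phi_k(t)+\phi_k(s)(1-\phi_k(t))\big)\,d\eta_+
\]
also tends to $0$ along $\omega$. Fix $\eps\in(0,\frac12)$ and finitely many functions $h_i$ in the unit ball of $L^1([0,1])$. Choose $k$ with $\gamma_k<\eps^3$ and $|\int(\phi_k-\frac12)h_i|<\eps$ for all $i$. Indicator functions are weak$^*$ dense in the $[0,1]$--valued functions on the set $\{\eps\le\phi_k\le1-\eps\}$. So there is a Borel set $A$ with
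\[
\{\phi_k>1-\eps\}\subseteq A\subseteq\{\phi_k\ge\eps\},\qquad\Big|\int(\chi_A-\phi_k)h_i\Big|<2\eps\quad\text{for all }i.
\]
If $t\in A$ and $s\notin A$, then $(1-\phi_k(s))\phi_k(t)\ge\eps^2$. Hence $\eta_+\{\chi_A(s)\ne\chi_A(t)\}\le\gamma_k/\eps^2<\eps$. This proves that $\eta_+$ is splittable.

Finally, let $\eta'$ be any splittable measure, with sets $A_n$. Pass to a subsequence such that $\sum_n\eta'\{\chi_{A_n}(s)\ne\chi_{A_n}(t)\}<\infty$ and
\[
\tfrac13|C|\le|C\cap A_n|\le\tfrac23|C|
\]
for every $C$ in the algebra generated by $A_1,\dots,A_{n-1}$. Then each function $f_m=\sum_{n\ge m}3^{-n}\chi_{A_n}$ has null level sets. By the Borel--Cantelli lemma, $\eta'$ is carried by $\bigcup_mR_{f_m}$.
\end{proof}

\begin{cor}\label{cor:small}
Let $\eta_0$ be an admissible measure such that $\eta_0(A\times A)=o(|A|)$ as $|A|\to0$; Lebesgue measure on $[0,1]^2$ is an example. If an admissible $\eta$ is not singular with respect to $\eta_0$, then $z_\eta$ has a nontrivial hyperinvariant subspace.
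\end{cor}
\begin{proof}
Let $f$ have null level sets. Divide $[0,1]$ into $n$ sets of measure $1/n$, each the preimage under $f$ of an interval. This gives $\eta_0(R_f)\le n\cdot o(1/n)$, so $\eta_0(R_f)=0$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{example}\label{ex:cantor}
Let $\gamma$ be the middle--thirds Cantor measure. Let $\eta$ be the part in $[0,1]^2$ of the image of $ds\,d\gamma(x)$ under $(s,x)\mapsto(s,s+x)$. This measure is singular, and $z_\eta$ is quasinilpotent by \cite[Proposition 4.14, Lemma 7.1]{D}. Oberlin~\cite{Ob} proved that convolution by $\gamma$ on the circle is bounded from $L^r$ to $L^2$ for some $r<2$. Hence $\eta(A\times A)\le C|A|^{1/2+1/r}$. So $z_\eta$ has a nontrivial hyperinvariant subspace, and so does $z_{\eta+\eta'}$ for every admissible $\eta'$.
\end{example}

The diagonal is a coincidence set, but it behaves differently from the others.

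\begin{lemma}\label{lem:diag}
If $\eta$ gives positive mass to the diagonal, then $z_\eta$ has a nontrivial hyperinvariant subspace.
\end{lemma}
\begin{proof}
By \cite[Proposition 4.5]{D}, we may write $z_\eta=z_1+z_2$, where $z_1,z_2$ are $*$--free over $B$ and correspond to the diagonal and off--diagonal parts of $\eta$. Then $z_1$ has the $*$--moments of $h\otimes c$, with $0\ne h\in B$ and $c$ circular. So $\mu_{z_1}\ne\delta_0$.

Let $\Delta$ be the Fuglede--Kadison determinant. The function $\zeta\mapsto\log\Delta(z_1-\lambda+\zeta z_2)$ depends only on $|\zeta|$, and it is subharmonic or identically $-\infty$ \cite[Lemma 2.8]{HS0}. Hence $\Delta(z_1-\lambda)\le\Delta(z_\eta-\lambda)$. If $\mu_{z_\eta}=\delta_0$, the right side is $|\lambda|$. Averaging logarithms over $|\lambda|=r$ then gives $\int\log\max(|\zeta|,r)\,d\mu_{z_1}(\zeta)\le\log r$ for all $r>0$, which forces $\mu_{z_1}=\delta_0$. So $\mu_{z_\eta}\ne\delta_0$, and \eqref{eq:N} fails.
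\end{proof}

\section{Some $L^\infty([0,1])$--circular operators without hyperinvariant subspaces}\label{sec:none}

The idea of using a measurable family of weighted shifts, with intertwiners between different members of the family, comes from~\cite{O1,O2}; see also~\cite{MT}. We need an additional decay property, so we give a complete construction.

Let $Y$ be the space of sequences $y=(\ell_i,v_i)_{i\in\Ints}$. Give it the probability measure $\nu$ under which all coordinates are independent, $\ell_i=k$ with probability $2^{-k}$ for $k\ge1$, and $v_i$ is uniform on $[0,1)$. The shift $(\theta y)_i=y_{i+1}$ is ergodic. Given $0=L_0<L_1<L_2<\cdots$, put
\[
w_i(y)=\exp\big(-L_{\ell_i}(1+v_i)\big),\qquad W_0=1,\qquad W_{n+1}=w_nW_n\quad(n\in\Ints).
\]
Note that $w_i=w_0\circ\theta^i$. Define $S$ on $\ell^2(\Ints;L^2(Y))$ by $(S\xi)_{n+1}=w_n\xi_n$. It is the direct integral of the weighted shifts $S_y\delta_n=w_n(y)\delta_{n+1}$ on $\ell^2(\Ints)$.

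\begin{lemma}\label{lem:S}
Given $1\le C_0\le C_1\le\cdots$, the numbers $L_k$ can be chosen so that
\begin{enumerate}
\item $S$ has no nontrivial hyperinvariant subspace;
\item there are operators $V_n$ on $L^2(Y)$, $n\in\Ints$, with $V_{n+1}w_n=w_nV_n$ and $\sup_nC_{|n|}\|V_n\|<\infty$, such that $V_01$ and $V_0^*1$ are indicators of sets of positive measure.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $J$ be a finite weighted shift matrix with nonzero weights. Its nonzero invariant subspaces are spanned by final segments of the basis. So if $\langle J^j\xi,\zeta\rangle=0$ for all $j\ge0$, then $\xi_i\zeta_i=0$ for every $i$.

Suppose $L_{k-1}$ has been chosen, and put $N_k=2\cdot4^k$. By compactness there is $\eps_k>0$ with the following property. If $J$ has size at most $N_k$ and weights in $[\exp(-2L_{k-1}),1]$, and $\|\xi\|,\|\zeta\|\le1$, then
\begin{equation}\label{eq:finite}
\max_{0\le j<N_k}|\langle J^j\xi,\zeta\rangle|\le\eps_k\quad\Longrightarrow\quad\max_i|\xi_i\zeta_i|\le1/k.
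\end{equation}
Choose $d_k>\max(L_{k-1},\log C_{4^{k+1}})$ with $N_k\exp(-d_k)\le\eps_k$, and put $L_k=2^kd_k$.

To \emph{adjust $y$ at $i$ by $d$} means to add $d/L_{\ell_i}$ to $v_i$ if $i\ge0$, and to subtract it if $i<0$. This multiplies $W_n$ by $\exp(-d)$ for $n>i$ in the first case and for $n\le i$ in the second. It leaves the other $W_n$ unchanged.

Suppose $\hat y$ is obtained from $y$ by adjustments at distinct places, where the places and the positive amounts are Borel functions of $(\ell_i)$. Let $Y'$ be a Borel set on which all the new $v_i$ lie in $[0,1)$. On $Y'$, the map $y\mapsto\hat y$ is injective and measure preserving, because for fixed $(\ell_i)$ it is the restriction of a translation of $(\Reals/\Ints)^\Ints$. Define contractions $V_n$ on $L^2(Y)$ by
\begin{equation}\label{eq:V}
(V_nh)(\hat y)=\frac{W_n(\hat y)}{W_n(y)}\,h(y)\qquad(y\in Y'),
\end{equation}
with $V_nh=0$ elsewhere. Then $V_{n+1}w_n=w_nV_n$, so $\bigoplus_nV_n$ commutes with $S$.

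To prove (ii), adjust by $d_k$, for every $k$, at the least $i\ge0$ and at the greatest $i<0$ with $\ell_i=k$. The new coordinates lie in $[0,1)$ with probability $\prod_k(1-2^{-k})^2>0$. By the Borel--Cantelli lemma, this event contains a set $Y'$ of positive measure on which, for some $k_0$ and all $k\ge k_0$, the two places lie in $[-4^k,4^k)$. For $k\ge k_0$ and $4^k\le|n|<4^{k+1}$, we get $\|V_n\|\le\exp(-d_k)\le1/C_{|n|}$. This proves (ii).

To prove (i), let $P$ be the projection onto a hyperinvariant subspace of $S$. It commutes with $L^\infty(Y)$, so it is a direct integral of $S_y$--invariant projections $P_y$. It also commutes with the unitary $\xi_n(y)\mapsto\xi_{n-1}(\theta y)$, since $S$ does. Thus, with $h(y)=\langle P_y\delta_0,\delta_0\rangle$, we have $\langle P_y\delta_n,\delta_n\rangle=h(\theta^ny)$.

Fix $k$. Let $r\ge0$ be least and $l<0$ greatest with $\ell_r,\ell_l\ge k$. This time let $\hat y$ be obtained by adjusting only at $r$ and $l$, by $d_k$. Let $Y_k$ be the set where the new coordinates lie in $[0,1)$ and $r-l\le N_k$. Then $\nu(Y_k)\to1$. Let $\Pi$ be the projection onto the span of $\delta_{l+1},\dots,\delta_r$, and put $g=\Pi+\exp(-d_k)(1-\Pi)$. Invariance of $P$ under the operator given by \eqref{eq:V} says that $(1-P_{\hat y})gP_y=0$ for almost every $y\in Y_k$. So the vectors $\xi=P_y\delta_0$ and $\zeta=(1-P_{\hat y})\delta_0$ satisfy
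\[
\langle S_{\hat y}^jg\xi,\zeta\rangle=0\qquad(j\ge0).
\]
Put $J=\Pi S_{\hat y}\Pi$. Its weights lie in $[\exp(-2L_{k-1}),1]$. Both $\|g-\Pi\|$ and $\|S_{\hat y}\Pi-J\|=w_r(\hat y)$ are at most $\exp(-d_k)$. Hence
\[
|\langle J^j\Pi\xi,\Pi\zeta\rangle|\le(j+1)\exp(-d_k)\le\eps_k\qquad(0\le j<N_k).
\]
By \eqref{eq:finite}, $h(y)(1-h(\hat y))\le1/k$ almost everywhere on $Y_k$.

As $k\to\infty$, any fixed finite set of coordinates is unchanged with probability tending to $1$. Approximating $h$ in $L^1$ by functions of finitely many coordinates, and using that $y\mapsto\hat y$ preserves measure, we get $\int_{Y_k}|h(\hat y)-h(y)|\,d\nu\to0$. Therefore $h(1-h)=0$, and almost every $P_y$ is diagonal. Invariance under $S_y$ now gives $h\le h\circ\theta$. By ergodicity $h$ is constant, so $P$ is $0$ or $1$.
\end{proof}

\begin{prop}\label{prop:reweight}
Let $\pi:[0,1]\to Y$ be measure preserving. Let $\eta'$ be an admissible measure carried by $\{(s,t)\mid\pi(s)=\theta\pi(t)\}$, and suppose $z_{\eta'}$ is injective. Then there is an admissible $\eta$, with the same null sets as $\eta'$, such that $z_\eta$ has no nontrivial hyperinvariant subspace.
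\end{prop}
\begin{proof}
Write $x=z_{\eta'}$, and use $\pi$ to regard $L^\infty(Y)\subseteq B$ and $L^2(Y)\subseteq L^2(M)$. By \eqref{eq:cov}, $\|ax-xa'\|_2^2=\int|a(s)-a'(t)|^2\,d\eta'$ for $a,a'\in B$. Hence
\begin{equation}\label{eq:twist}
hx=x\,(h\circ\theta),\qquad h\in L^2(Y).
\end{equation}
Since $x$ is injective, there is an increasing sequence $C_n\ge\max(1,\|x\|^n)$ with $\tau(1_{[0,1/C_n]}(|x^n|))\le2^{-n}$. Apply Lemma~\ref{lem:S} to it, and put $z=xw_0$. This is the operator $z_\eta$ for $d\eta=w_0(\pi(t))^2\,d\eta'$.

Let $U$ be the bilateral shift, and let $Z=z\otimes U$ act on $\ell^2(\Ints;L^2(M))$. A $*$--moment of $z$ vanishes unless it contains $z$ and $z^*$ equally often, so $Z$ and $z$ have the same $*$--moments. It therefore suffices to treat $Z$.

We claim that the ranges of the bounded operators $X$ with $ZX=XS$ span a dense subspace. The projections
\[
r_N=\bigwedge_{n\ge N}1_{(1/C_n,\infty)}(|x^{*n}|)
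\]
increase to $1$. For $m\in r_NM$, the operators $m_n=x^nm$, $n\in\Ints$, are bounded, with $\|m_n\|=O(C_{|n|})$. Define $X_n:L^2(Y)\to L^2(M)$ by
\[
X_nh=\big((V_nh)\circ\theta^{-n}\big)\,m_n.
\]
These operators are uniformly bounded. By \eqref{eq:twist},
\[
zX_nh=\big((w_nV_nh)\circ\theta^{-n-1}\big)\,m_{n+1}=X_{n+1}w_nh.
\]
So $X=\bigoplus_nX_n$ satisfies $ZX=XS$. Write $V_01=\chi_E$. Letting $m$ vary, we see that the closed span in question contains $\chi_EL^2(M)\otimes\delta_0$. This span is $Z$--hyperinvariant, hence invariant under $1\otimes U^{\pm1}$ and $z\otimes1$. Since $z$ has dense range, the closure of $z^n\chi_EL^2(M)$ is $\chi_{\theta^nE}L^2(M)$ for $n\ge0$. The claim follows by ergodicity.

In the same way, the ranges of the bounded operators $X'$ with $Z^*X'=X'S^*$ span a dense subspace. For this, use
\[
X_n'h=\big((V_n^*h)\circ\theta^{-n}\big)\,(x^*)^{-n}m,
\]
with $|x^n|$ in place of $|x^{*n}|$ in the definition of $r_N$.

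Now let $K\ne0$ be $Z$--hyperinvariant. Choose $X'$ and $\xi\in K$ with $X'^*\xi\ne0$. By Lemma~\ref{lem:S}(i), the vectors $AX'^*\xi$, with $A$ commuting with $S$, are dense. Each operator $XAX'^*$ commutes with $Z$. So $K$ contains the range of every $X$, and $K$ is the whole space.
\end{proof}

\begin{thm}\label{thm:iff}
For an admissible measure $\eta_0$, the following are equivalent.
\begin{itemize}
\item[(a)] For every admissible $\eta$ that is not singular with respect to $\eta_0$, the operator $z_\eta$ has a nontrivial hyperinvariant subspace.
\item[(b)] $\eta_0(R\cap\{s\ne t\})=0$ for every coincidence set $R$.
\end{itemize}
\end{thm}
\begin{proof}
Assume (b), and suppose $z_\eta$ has no nontrivial hyperinvariant subspace. By Theorem~\ref{thm:main} and Lemma~\ref{lem:diag}, $\eta$ is carried by countably many sets $R\cap\{s\ne t\}$. So $\eta$ is singular with respect to $\eta_0$. This proves (a).

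Suppose (b) fails for $R=R_f$. Then $[0,1]$ can be divided into two intervals $I,J$ of positive length such that the restriction $\eta_1$ of $\eta_0$ to $R_f\cap(I\times J)$ is nonzero. The images under $f$ of normalized Lebesgue measure on $I$ and on $J$ are atomless. Lyapunov's convexity theorem lets us bisect any Borel set simultaneously for these two measures. Repeated bisection gives a Borel map $\kappa:\Reals\to Y$ that carries both of them to $\nu$. Put
\[
\pi=\theta\circ\kappa\circ f\quad\text{on }I,\qquad\pi=\kappa\circ f\quad\text{on }J.
\]
Then $\pi$ is measure preserving, and $\pi(s)=\theta\pi(t)$ almost everywhere for $\eta_1$.

Disintegrate normalized Lebesgue measure on $I$ over $\pi$ as $\int\lambda_y\,d\nu(y)$, and put
\[
\eta_I=|I|\int\lambda_{\theta y}\times\lambda_y\,d\nu(y).
\]
Both marginals of $\eta_I$ equal Lebesgue measure on $I$. Define $\eta_J$ in the same way, and let $\eta'=\eta_1+\eta_I+\eta_J$. This measure is admissible and is carried by $\{\pi(s)=\theta\pi(t)\}$.

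Since $\eta'(J\times I)=0$, the operator $z_{\eta'}$ is block triangular. The covariance maps of its two diagonal blocks are unital. By the moment formula \cite[Remark 4.4]{D}, each block has the $*$--moments of a standard circular operator, and so is injective. Hence $z_{\eta'}$ is injective. Proposition~\ref{prop:reweight} now gives an admissible $\eta$ with $\eta_1\ll\eta$ for which $z_\eta$ has no nontrivial hyperinvariant subspace. So (a) fails.
\end{proof}

\end{document}
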